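# The full large deviation principle for local functions of random interlacements and simple random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sznitman found the exponential cost, at speed $N^{d-2}$, for the average of a bounded non-decreasing local function of the interlacement occupation times to exceed its mean. We prove a full, process-level large deviation principle, for interlacements and for simple random walk. It covers every Borel local function of growth $o(|\ell|^{d/(d-2)})$, without monotonicity or continuity. This gives the upper bounds that Sznitman left open for deficit events and for unbounded functions. The growth condition is optimal, and for the critical power we find the rate function, which contains an additional condensation term. We also obtain the exact cost of an atypically dense infinite vacant cluster, and an averaged local form of the "Swiss cheese" picture.

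## 1. Introduction

### 1.1 Setting

Throughout, $d\ge3$, $p=d/(d-2)$ and $q=2p$. Let $P_y$ be the law of the rate-one simple random walk $X$ on $\mathbb Z^d$ started at $y$. Write $\mathcal L$ for its generator, $G$ for its Green function and $L^X$ for its field of total occupation times. Set
$$\mathcal E(h)=\frac1{2d}\sum_{\text{edges }\{x,y\}}(h_x-h_y)^2,\qquad S=\inf\{\mathcal E(h):\ h\text{ finitely supported},\ \|h\|_q=1\}.$$
By the Sobolev inequality on $\mathbb Z^d$, $S>0$.

Let $L^v$ be the occupation field of continuous-time random interlacements at level $v\ge0$, so that $\mathbb E L^v_0=v$. Its support is $\mathcal I^v$, and $\mathcal V^v=\mathbb Z^d\setminus\mathcal I^v$ is the vacant set. We fix $u\ge0$ and treat two models together:
$$L=L^u\ \text{ if }u>0,\qquad L=L^X\text{ under }P_0\ \text{ if }u=0.$$
In both cases $\mathbb P$ denotes the underlying probability.

A *local function* is a Borel map $F:[0,\infty)^{\mathbb Z^d}\to\mathbb R$ that depends only on the coordinates in a finite set $K$. Write $|\ell|_K=\sum_{y\in K}\ell_y$. We call $F$ *subcritical* if it is bounded on each set $\{|\ell|_K\le M\}$ and $F(\ell)=o(|\ell|_K^p)$ as $|\ell|_K\to\infty$. We also consider the critical function $F_*(\ell)=\ell_0^p$. Put $\theta_F(v)=\mathbb E F(L^v)$.

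Let $\dot H^1=\{\varphi\in L^q(\mathbb R^d):\nabla\varphi\in L^2\}$. A *profile* is a function $f\ge0$ with $f-\sqrt u\in\dot H^1$. Its energy is
$$I(f)=\frac1{2d}\int_{\mathbb R^d}|\nabla f|^2.$$
A *weight* is a bounded, compactly supported, Riemann integrable function $\chi$ on $\mathbb R^d$. With $\tau_x\ell=\ell_{x+\cdot}$, define
$$\langle\chi,F\rangle_N=N^{-d}\sum_{x}\chi(x/N)F(\tau_xL),\qquad \langle\chi,F\rangle_f=\int\chi(z)\,\theta_F(f(z)^2)\,dz .$$

For $A\subset\mathbb R^d$ let $A_N=NA\cap\mathbb Z^d$, and let $B(x,r)$ denote lattice sup-norm balls. Fix a bounded Jordan measurable set $D$ with $|D|>0$, and put
$$M_N(F)=\frac1{|D_N|}\sum_{x\in D_N}F(\tau_xL),\qquad \Theta_F(f)=\frac1{|D|}\int_D\theta_F(f^2),$$
$$J_F(\nu)=\inf\{I(f):\ \Theta_F(f)=\nu\}.$$
Infima over $f$ always range over profiles, and $\inf\emptyset=\infty$.

### 1.2 Previous results

Li and Sznitman [LS15] proved the large deviation principle (LDP) for the occupation density profile. This is the case $F(\ell)=\ell_0$, $u>0$.

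The main theorem of Sznitman [S19, Corollary 5.9] concerns $F$ *bounded and non-decreasing* with $F(0)=0$, and $D$ a cube or a smooth domain. For $u>0$ and $\theta_F(u)<\nu<\sup\theta_F$, it states that
$$\lim_N N^{2-d}\log\mathbb P[M_N(F)>\nu]=-J_F(\nu).\tag{1}$$
For the walk, the upper bound in (1) is [S19, Corollary 5.11]. Chiarini and Nitzschner [CN] proved the matching lower bound.

For deficit events $\{M_N(F)<\nu\}$ and for unbounded $F$, [S19] gives only lower bounds. The obstacles to the upper bounds are discussed in its Remarks 4.6, 5.2 and 5.5.

Some non-local events have also been treated. Li and Zhuang [LZ] found the cost of a small capacity of $\mathcal I^u$ in a box. The cost of an *excess* of points disconnected from the boundary of an enclosing box follows from [S21, S23] and the sharpness theorem of [DGRST].

To my knowledge, (1) and its analogue for the walk are the best known results for general nonlinear local functions.

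### 1.3 New results

Given weights $\chi_1,\dots,\chi_k$ and subcritical functions $F_1,\dots,F_k$, set
$$Y_N=(\langle\chi_i,F_i\rangle_N)_{i\le k},\quad Y(f)=(\langle\chi_i,F_i\rangle_f)_{i\le k},\quad Z_N=\langle1_D,F_*\rangle_N,\quad Z(f)=\langle1_D,F_*\rangle_f .$$

**Theorem 1.** *For every $u\ge0$, the pair $(Y_N,Z_N)$ satisfies the LDP on $\mathbb R^{k+1}$ with speed $N^{d-2}$ and good rate function*
$$J(y,z)=\inf\{I(f)+S\,m^{1/p}:\ m\ge0,\ Y(f)=y,\ Z(f)+m=z\}.$$
*The infimum is attained when it is finite. In particular, $Y_N$ satisfies the LDP with good rate function $\inf\{I(f):Y(f)=y\}$.*

The parameter $m$ is the mass of a condensate, which subcritical functions do not see.

Theorem 1 yields a process-level LDP (see Section 5). Give the empirical field $N^{-d}\sum_x\delta_{(x/N,\tau_xL)}$ the topology generated by all pairs $(\chi,F)$ with $F$ subcritical. Its rate function equals $I(f)$ at the measure $dz\,\mathbb P[L^{f(z)^2}\in d\ell]$, and is infinite at every point not of this form.

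The next theorem is the direct improvement of (1).

**Theorem 2.** *Let $u\ge0$ and let $F$ be subcritical. Suppose that either*

- *$\mathcal A_N=\{M_N(F)>\nu\}$ with $\theta_F(u)<\nu<\sup\theta_F$, or*
- *$\mathcal A_N=\{M_N(F)<\nu\}$ with $\inf\theta_F<\nu<\theta_F(u)$.*

*Then*
$$\lim_N N^{2-d}\log\mathbb P[\mathcal A_N]=-J_F(\nu)\in(-\infty,0).$$
*The set $\mathcal M$ of minimisers for $J_F(\nu)$ is non-empty. For every $Y_N$ as above and every $\delta>0$,*
$$\limsup_N N^{2-d}\log\mathbb P\big[\operatorname{dist}(Y_N,Y(\mathcal M))\ge\delta\ \big|\ \mathcal A_N\big]<0 .$$

This covers, for example, a deficit of $|\mathcal I^u\cap D_N|$, both tails of the number of edges between $\mathcal I^u$ and $\mathcal V^u$, and the self-intersection local time $\sum_{x\in D_N}L_x^2$ in $d=3$.

The condition $o(|\ell|_K^p)$ cannot be weakened to $O(|\ell|_K^p)$.

**Theorem 3.** *For every $d\ge3$, every $u\ge0$ and all large $\nu$,*
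$$\liminf_N N^{2-d}\log\mathbb P[M_N(F_*)>\nu]>-J_{F_*}(\nu).$$

We also treat a non-local deficit event. Let $u_*$ be the percolation threshold of the vacant set, and let $\mathcal C^u_\infty$ be its infinite cluster. Let $\vartheta(v)$ be the probability that $0$ is not in an infinite cluster of $\mathcal V^v$.

**Theorem 4.** *If $0<u<u_*$ and $0<\nu<\vartheta(u)$, then*
$$\lim_N N^{2-d}\log\mathbb P\big[|D_N\setminus\mathcal C^u_\infty|\le\nu|D_N|\big]=-\min\Big\{I(f):\ \int_D\vartheta(f^2)\le\nu|D|\Big\}.$$

Finally, a walk conditioned to have a small range is expected to look locally like interlacements at a slowly varying level. This is the "Swiss cheese" picture of [BBH], as interpreted in [S19, Remark 6.2] and [LZ]. See [EP] for the macroscopic profile. We prove the local statement in a spatially averaged form.

Fix a bounded local function $F$. Cut $[0,1)^d$ into $k^d$ equal cubes $Q$, and let
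$$\mathrm{Err}_{N,k}(\ell)=k^{-d}\sum_Q\Big|\frac1{|Q_N|}\sum_{x\in Q_N}F(\tau_x\ell)-\theta_F\Big(\frac1{|Q_N|}\sum_{x\in Q_N}\ell_x\Big)\Big| .$$
Let $L^{(N)}$ be the occupation field of the walk up to its $N^d$-th jump.

**Theorem 5.** *Let $a,\delta>0$ and $k\ge k_0(d,F,a,\delta)$. For any events $\mathcal A_N$ with $P_0[\mathcal A_N]\ge e^{-aN^{d-2}}$ for large $N$,*
$$P_0\Big[\sup_{x\in\mathbb Z^d}\mathrm{Err}_{N,k}(\tau_xL^{(N)})>\delta\ \Big|\ \mathcal A_N\Big]\longrightarrow0 .$$

This applies to the event that the first $N^d$ steps visit at most $bN^d$ sites, for any $b>0$. Indeed, staying in a cube of side $cN$ for $N^d$ steps has probability $e^{-O(N^{d-2})}$.

### 1.4 Method

Adding an independent squared free field to $L$ gives a squared shifted free field. By Gaussian isoperimetry, that field is a typical field plus a function of controlled energy, outside an event of exactly the right cost. We then remove the added field by deconvolution of empirical Laplace transforms. This replaces the coarse graining of [S19] and uses no monotonicity. The lower bound is deduced from the upper bound by tilting.

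Several ingredients have precedents. Bolthausen and Deuschel [BD] proved the process-level LDP at this speed for the free field. Castell [C] used Eisenbaum's isomorphism and the lattice Sobolev constant for critical self-intersection local times. Deriving large deviation bounds from isoperimetry goes back to Ben Arous and Ledoux [BL]. The tilts are those of [LS14] and [L17].

## 2. Tools

Let $\xi$ be a centred Gaussian field with covariance $G/2$, independent of everything else. Its Cameron–Martin space $\mathcal H$ is the completion of the finitely supported functions in the norm $\sqrt{2\mathcal E}$. The inequality $S\|h\|_q^2\le\mathcal E(h)$ extends to $\mathcal H$. The balls $\mathcal H_t=\{h\in\mathcal H:\mathcal E(h)\le t\}$ are compact in the product topology.

**(A) Isomorphisms.** By [S12], $L^v+\xi^2$ has the law of $(\xi+\sqrt v)^2$. By Eisenbaum's theorem [MR, Theorem 8.1.1], for $s>0$ and bounded measurable $\Phi$,
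$$E_y\otimes\mathbb E\big[\Phi(L^X+(\xi+s)^2)\big]=\mathbb E\big[(1+\xi_y/s)\,\Phi((\xi+s)^2)\big].$$

**(B) Isoperimetry** [B]. If $\mathcal T\subset\mathbb R^{\mathbb Z^d}$ is closed and $\mathbb P[\xi\in\mathcal T]\ge1/2$, then $\mathbb P[\xi\notin\mathcal T+\mathcal H_t]\le e^{-t}$.

**(C) Tilted interlacements** ([LS14]; see [S19, (1.14) and Lemma 1.2]). Let $u>0$, let $h>0$ equal $\sqrt u$ outside a finite set, and let $V=-\mathcal Lh/h$. Then $\exp(\sum_xV_xL^u_x)\,\mathbb P$ is a probability measure, under which $L^u_x$ has mean $h_x^2$.

**(D) Doob transform.** Let $h\ge0$ have finite connected support $\Lambda\ni0$, and let $V=-\mathcal Lh/h$ on $\Lambda$. The chain on $\Lambda$ with jump rates $h_y/(2d\,h_x)$ from $x$ to a neighbour $y$ is reversible for $h^2$. Started at $0$ and run up to time $t$, it has $P_0$-density
$$\frac{h_{X_t}}{h_0}\exp\Big(\int_0^tV_{X_s}\,ds\Big)1\{X_{[0,t]}\subset\Lambda\}.$$

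**(E) Two elementary properties of both models.**

1. Let $n_x$ be the number of visits to $x$. Given $(n_x)_x$, the variables $L_x$ are independent, and $L_x$ is a sum of $n_x$ independent standard exponential variables.
2. Given $\{L_x>0\}$, the field $L$ has the law of $L'+L^X$, where $X$ has law $P_x$ and is independent of the field $L'$.

For the walk, (E2) is the strong Markov property. For interlacements, take for $X$ the future, after its first visit to $x$, of the trajectory of smallest label that visits $x$.

We also use standard facts on $\dot H^1$ from [LL, Chapters 7 and 8]. In particular, $C_c^\infty$ is dense in $\dot H^1$, and each set of profiles $\{I\le a\}$ is compact in $L^2_{\rm loc}$ and bounded in $L^q_{\rm loc}$.

For subcritical $F$, the truncation $F^M=F\,1\{|\ell|_K\le M\}$ is bounded, and
$$|F-F^M|(\ell)\le\varepsilon_M\sum_{y\in K}\ell_y^p,\qquad\text{where }\varepsilon_M\to0\text{ as }M\to\infty.\tag{2}$$

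**Lemma 6.**

1. *If $F$ is bounded, then $\theta_F$ is Lipschitz. If $F$ is subcritical, then $\theta_F$ is continuous and $\theta_F(v)=o(v^p)$ as $v\to\infty$.*
2. *The function $\theta_{F_*}$ is continuous, and $\theta_{F_*}(c^2)^{1/q}\le|c|+\|\xi_0\|_q$.*
3. *If $f_j\to f$ in $L^q_{\rm loc}$, and $F$ is subcritical or $F=F_*$, then $\theta_F(f_j^2)\to\theta_F(f^2)$ in $L^1_{\rm loc}$. For subcritical $F$, it suffices that $f_j\to f$ in $L^2_{\rm loc}$ with $(f_j)$ bounded in $L^q_{\rm loc}$.*

*Proof.* The fields $L^v$ increase with $v$, and $L^v$ differs from $L^{v'}$ on $K$ with probability at most $|v-v'|\operatorname{cap}(K)$. This gives the Lipschitz bound. By (A), $\theta_{F_*}(c^2)\le\mathbb E|\xi_0+c|^q$, and the continuity of $\theta_{F_*}$ follows by dominated convergence. By (2), $|\theta_F-\theta_{F^M}|\le\varepsilon_M|K|\,\theta_{F_*}$, which completes the proof of part 1. Part 3 follows from these bounds and Vitali's theorem. ∎

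## 3. The main estimate

We regard a configuration as a pair $\omega=(n,\ell)$ of visit counts and occupation times.

**Proposition 7.** *Fix subcritical functions $F_1,\dots,F_k$. There are measurable functions $C_N(\omega)\in[0,\infty]$ with the following properties.*

**(a)** *For every real $a$, $\ \limsup_NN^{2-d}\log\mathbb P[C_N>a]\le-a$. If $u=0$, this also holds with $\sup_yP_y$ in place of $\mathbb P$.*

**(b)** *Suppose that $N_j\to\infty$ and $\limsup_jC_{N_j}(\omega_j)\le a<\infty$. Then there are a profile $f$ and a number $m\ge0$ with*
$$I(f)+Sm^{1/p}\le a$$
*such that, along a subsequence,*
$$Z_{N_j}(\omega_j)\to Z(f)+m,\qquad \langle\chi,F_i\rangle_{N_j}(\omega_j)\to\langle\chi,F_i\rangle_f\quad\text{for all $i$ and all weights $\chi$}.$$

*Proof.* In this proof, $Q$ ranges over half-open boxes with rational corners, and $\lambda$ ranges over finitely supported non-negative rational functions on $\mathbb Z^d$. Put $e_\lambda(\ell)=\exp(-\sum_y\lambda_y\ell_y)$. Let $\mathcal F$ be the countable family of bounded local functions
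$$e_\lambda,\qquad F_i^M,\qquad(\ell_0\wedge M)^p\qquad(M\in\mathbb N).$$

**Step 1: holding times.** For $F\in\mathcal F$, let $\widehat F(n)=\mathbb E[F(L)\mid n]$, computed from (E1). This is a bounded local function of $n$, and it is the same for the walk and for every level. Consider the inequality
$$\Big|N^{-d}\sum_{x\in Q_N}\big(F(\tau_xL)-\widehat F(\tau_xn)\big)\Big|\le N^{-1/2}.\tag{3}$$
Given $n$, the sum splits into a bounded number of sums of independent, bounded, centred variables. By Hoeffding's inequality, (3) fails with probability at most $Ce^{-cN^{d-1}}$, where $c$ and $C$ depend only on $(Q,F)$.

Enumerate the pairs $(Q,F)$. For the $j$-th pair, this bound is at most $2^{-j}e^{-N^{d-3/2}}$ once $N\ge N(j)$. Let $\Omega_N$ be the event that (3) holds for all $j$ with $N(j)\le N$. Then $\mathbb P[\Omega_N^c]\le e^{-N^{d-3/2}}$.

**Step 2: typical Gaussian fields.** Enumerate the triples $(Q_j,\lambda_j,\Psi_j)$, where $\Psi_j(\zeta)$ is either $|\zeta_0|^{2q}$ or one of the functions $e_\lambda((\zeta+c)^2)$ with $c\in\mathbb Q$. Define the continuous function
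$$\delta_N(\ell,\zeta)=\sum_j2^{-j}\Big(1\wedge\Big|N^{-d}\sum_{x\in(Q_j)_N}e_{\lambda_j}(\tau_x\ell)\big(\Psi_j(\tau_x\zeta)-\mathbb E\Psi_j(\xi)\big)\Big|\Big).$$
Since $G(0,x)\to0$, the covariance of $\Psi_j(\xi)$ and $\Psi_j(\tau_x\xi)$ tends to $0$ as $x\to\infty$. Since $0\le e_\lambda\le1$, a variance bound gives
$$\eta_N:=4\sup_\ell\mathbb E\,\delta_N(\ell,\xi)\to0 .$$
The closed set $\mathcal T_N(\ell)=\{\zeta:\delta_N(\ell,\zeta)\le\eta_N\}$ therefore satisfies
$$\mathbb P[\xi\in\mathcal T_N(\ell)]\ge3/4\quad\text{for every deterministic }\ell.\tag{4}$$

**Step 3: definition of $C_N$ and proof of (a).** Put $(\sigma_N,s_N)=(0,\sqrt u)$ if $u>0$, and $\sigma_N=s_N=1/N$ if $u=0$. For $a\ge0$ let
$$\Sigma_N(a)=\{(\zeta+h+s_N)^2:\ \zeta\in\mathcal T_N(0),\ h\in\mathcal H_{aN^{d-2}}\}.$$
These sets are closed and increase with $a$. Set $C_N=\infty$ outside $\Omega_N$. On $\Omega_N$, set
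$$C_N(n,\ell)=\inf\big\{a\ge0:\ \mathbb P[\ell+(\xi+\sigma_N)^2\in\Sigma_N(a)]\ge1/2\big\},$$
where the probability refers to $\xi$ only. By Fubini's theorem, for $a\ge0$,
$$\mathbb P[C_N>a]\le\mathbb P[\Omega_N^c]+2\,\mathbb P[L+(\xi+\sigma_N)^2\notin\Sigma_N(a)].$$
By (B) and (4), $\mathbb P[(\xi+s_N)^2\notin\Sigma_N(a)]\le e^{-aN^{d-2}}$. For $u>0$, (a) now follows from (A).

For the walk, (A) and Hölder's inequality bound the last term of the display by
$$2\,\|1+N\xi_0\|_r\,e^{-(1-1/r)aN^{d-2}}.$$
This holds for every $r>1$ and every starting point, so (a) follows again. For $a<0$, (a) is trivial.

**Step 4: the profile.** We turn to (b). Index the given sequence by $N$, and write $\omega_N=(n^N,\ell^N)$. We may assume that all $C_N(\omega_N)$ are finite, so that $\omega_N\in\Omega_N$.

Since $3/4+1/2>1$, there are $\xi^N\in\mathcal T_N(\ell^N)$, $\zeta^N\in\mathcal T_N(0)$ and $h^N\in\mathcal H$ such that
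$$\ell^N+(\xi^N+\sigma_N)^2=(\zeta^N+h^N+s_N)^2,\qquad\limsup_NN^{2-d}\mathcal E(h^N)\le a.\tag{5}$$
The rest of the proof is deterministic.

For a lattice function $h$, write $\bar h(z)=h_{\lfloor Nz\rfloor}$. Let $\nabla^N$ be the vector of forward difference quotients with step $1/N$. Since $2d/q=d-2$,
$$S\|\bar h\|_q^2\le N^{2-d}\mathcal E(h)=\tfrac1{2d}\|\nabla^N\bar h\|_2^2\qquad(h\in\mathcal H).\tag{6}$$
Moreover, $\|\bar h(\cdot+w)-\bar h\|_2\le C(|w|+1/N)\|\nabla^N\bar h\|_2$ for $w\in\mathbb R^d$.

By the Kolmogorov–Riesz theorem, along a subsequence, $\bar h^N$ converges in $L^2_{\rm loc}$ to some $\varphi\in L^q$. Summation by parts shows that $\nabla^N\bar h^N\to\nabla\varphi$ weakly in $L^2$. Hence $\varphi\in\dot H^1$, and expanding the square gives
$$\limsup_N\tfrac1{2d}\|\nabla^N\bar h^N-\nabla\varphi\|_2^2\le a-I(\varphi).$$
Apply (6) to $h^N-\psi(\cdot/N)$ with $\psi\in C_c^\infty$. Let $N\to\infty$, and then let $\psi\to\varphi$ in $\dot H^1$. We obtain
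$$I(\varphi)+S\rho^2\le a,\qquad\text{where }\rho=\limsup_N\|\bar h^N-\varphi\|_q.\tag{7}$$
Set $f=|\sqrt u+\varphi|$. This is a profile, and $I(f)=I(\varphi)$.

**Step 5: deconvolution.** Let $\gamma_\lambda(c)=\mathbb E\,e_\lambda((\xi+c)^2)$. By (A) and the symmetry of $\xi$,
$$\gamma_\lambda(c)=\gamma_\lambda(0)\,\theta_{e_\lambda}(c^2),\qquad\gamma_\lambda(0)>0.$$
From (5),
$$N^{-d}\sum_{x\in Q_N}e_\lambda(\tau_x\ell^N)\,e_\lambda\big(\tau_x(\xi^N+\sigma_N)^2\big)=N^{-d}\sum_{x\in Q_N}e_\lambda\big(\tau_x(\zeta^N+h^N+s_N)^2\big).$$
The map $\zeta\mapsto e_\lambda(\zeta^2)$ is a Lipschitz function of finitely many coordinates. As $\sigma_N\to0$ and $\xi^N\in\mathcal T_N(\ell^N)$, the left side equals $\gamma_\lambda(0)\langle1_Q,e_\lambda\rangle_N+o(1)$.

For the right side, let $\psi$ take constant rational values on the boxes of a finite rational partition of $Q$. In the term indexed by $x$, replace $\tau_xh^N+s_N$ by the constant $\psi(x/N)$. Since $\bar h^N+s_N\to\varphi+\sqrt u$ in $L^1_{\rm loc}$, the total error is at most
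$$C\|\sqrt u+\varphi-\psi\|_{L^1(Q)}+o(1).$$
Since $\zeta^N\in\mathcal T_N(0)$, the modified sum tends to $\int_Q\gamma_\lambda(\psi)$. Letting $\psi\to\sqrt u+\varphi$ in $L^1(Q)$, we see that the right side tends to $\int_Q\gamma_\lambda(\sqrt u+\varphi)$.

Dividing by $\gamma_\lambda(0)$ gives
$$\langle1_Q,e_\lambda\rangle_N\to\langle1_Q,e_\lambda\rangle_f\qquad\text{for all }Q,\lambda.\tag{8}$$

**Step 6: bounded Borel functions.** Fix $Q$ and a finite set $K\subset\mathbb Z^d$. Let $\pi_v$ be the law of the visit counts in $K$ of interlacements at level $v$. On the countable set $\mathbb N^K$, consider the measures
$$\mu_N=N^{-d}\sum_{x\in Q_N}\delta_{(\tau_xn^N)|_K},\qquad\mu=\int_Q\pi_{f(z)^2}\,dz .$$
We have $\widehat{e_\lambda}(n)=\prod_y(1+\lambda_y)^{-n_y}$. By (3) and (8), the generating function of $\mu_N$ therefore converges to that of $\mu$ at every rational point of $(0,1]^K$. Hence every pointwise subsequential limit of $\mu_N$ equals $\mu$. The total masses converge too, so $\mu_N\to\mu$ in total variation.

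Using (3) again, $\langle1_Q,F\rangle_N\to\langle1_Q,F\rangle_f$ for every $F\in\mathcal F$. Any weight lies between two step functions on rational boxes whose integrals are arbitrarily close. Thus
$$\langle\chi,F\rangle_N\to\langle\chi,F\rangle_f\qquad\text{for all weights }\chi\text{ and all }F\in\mathcal F.\tag{9}$$

**Step 7: unbounded functions and the condensate.** By (5),
$$(\bar\ell^N)^{1/2}\le|\bar h^N-\varphi|+w_N,\qquad w_N=|\bar\zeta^N|+|\varphi|+s_N.\tag{10}$$
Since $\zeta^N\in\mathcal T_N(0)$, the sequence $\bar\zeta^N$ is bounded in $L^{2q}_{\rm loc}$. Hence $(w_N^q)$ is uniformly integrable on bounded sets. Together with (6), this shows that $(\bar\ell^N)^p$ is bounded in $L^1_{\rm loc}$. By (2), the convergence (9) then extends from the truncations $F_i^M$ to $F_i$.

Pass to a further subsequence along which $Z_N$ converges, and write the limit as $Z(f)+m$. By (9) for $(\ell_0\wedge M)^p$ and monotone convergence,
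$$m=\lim_{M\to\infty}\lim_N\ N^{-d}\sum_{x\in D_N}\big((\ell_x^N)^p-M^p\big)_+\ \ge0 .$$
Let $E_{N,M}$ be the union of the cells $(x+[0,1)^d)/N$ over those $x\in D_N$ with $\ell^N_x>M$. These sets lie in a fixed bounded set, and $|E_{N,M}|\le CM^{-p}$. By (10) and uniform integrability,
$$m^{1/q}\le\rho+\lim_{M\to\infty}\sup_N\|w_N1_{E_{N,M}}\|_q=\rho .$$
Thus $m^{1/p}\le\rho^2$, and (7) completes the proof. ∎

## 4. The lower bound

**Proposition 8.** *Let $f$ be a profile, let $m\ge0$, and let $O$ be an open set containing $(Y(f),Z(f)+m)$. Then*
$$\liminf_NN^{2-d}\log\mathbb P[(Y_N,Z_N)\in O]\ge-I(f)-Sm^{1/p}.$$

*Proof.* We may assume that $f$ has the following form. Here $U=(-R,R)^d$ contains $\overline D$, $R$ is an integer, and $\varphi\in C_c^\infty(U)$.

- If $u>0$, then $f=\sqrt u+\varphi>0$.
- If $u=0$, then $f=\varphi+\kappa1_U\prod_i\cos(\pi z_i/2R)$, with $\varphi\ge0$ and $\kappa>0$.

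Indeed, cutting off and mollifying $f-\sqrt u$ preserves the bound $f-\sqrt u\ge-\sqrt u$. We then multiply $\varphi$ by a constant slightly below $1$ when $u>0$, or take $\kappa$ small when $u=0$. So these profiles are dense for the $\dot H^1$ distance. The maps $I$, $Y$ and $Z$ are continuous for this distance, by Lemma 6.

**Step 1: the tilt.** Put $f_N=f(\cdot/N)$. Define $W=-\Delta f/(2df)$ on $U$ and $V_N=-\mathcal Lf_N/f_N$ on $U_N$, and extend both by $0$. Then $W$ is a weight, and
$$\sup_x|N^2V_N(x)-W(x/N)|\to0 .$$
This follows from Taylor's formula, except near $\partial U$ when $u=0$. There we have exactly $W=\pi^2/(8R^2)$ and $V_N=1-\cos(\pi/(2RN))$.

Write $\langle\chi\rangle_N=N^{-d}\sum_x\chi(x/N)L_x$. We define probabilities $\widetilde{\mathbb P}_N\ll\mathbb P$ and events $\mathcal G_N$ such that $\widetilde{\mathbb P}_N[\mathcal G_N]\ge1/2$ for large $N$ and, uniformly on $\mathcal G_N$,
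$$\langle W\rangle_N=O(1),\qquad N^{2-d}\log\frac{d\widetilde{\mathbb P}_N}{d\mathbb P}=\langle W\rangle_N+o(1).\tag{11}$$

For $u>0$, use (C) with $h=f_N$, and let $\mathcal G_N=\{\langle1_U\rangle_N\le3\int_Uf^2\}$. Then (11) holds, and Markov's inequality gives the probability bound.

For $u=0$, use the density in (D) with $h=f_N$ and $t=N^d\int f^2$. Let $\mathcal G_N$ be the event that the walk stays in $U_N$ until time $t$, and afterwards spends time at most $N^{5/2}$ in $(2U)_N$. After time $t$ the process is a simple random walk, whose expected time in $(2U)_N$ is $O(N^2)$. So $\widetilde{\mathbb P}_N[\mathcal G_N]\to1$. Since $cN^{-d}\le f_N\le C$ on $U_N$, (11) holds. In this case we also have, uniformly on $\mathcal G_N$,
$$\langle1_U\rangle_N\to\int f^2,\qquad\langle1_{2U\setminus U}\rangle_N\to0.\tag{12}$$

**Step 2: a uniqueness property.** Integration by parts gives $I(f)=\int Wf^2$. Let $g$ be a profile with $I(g)\le\int Wg^2$. If $u=0$, assume also that $g=0$ on $2U\setminus U$ and $\int_Ug^2=\int f^2$. We claim that $g=f$.

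For $u>0$, integration by parts gives
$$I(g)-\int Wg^2=\frac1{2d}\int f^2\,|\nabla(g/f)|^2 .$$
So $g/f$ is constant. The constant is $1$ because $g-f\in L^q$.

For $u=0$, we have $g1_U\in H_0^1(U)$ and $I(g)=I(g1_U)+I(g1_{U^c})$. The function $f\in H^1_0(U)$ is a positive solution of $\frac1{2d}\Delta f+Wf=0$. It is therefore the principal Dirichlet eigenfunction of this operator, and the eigenvalue $0$ is simple. Hence $I(g1_U)\ge\int Wg^2$, with equality only if $g1_U$ is a multiple of $f$. It follows that $g1_{U^c}=0$ and that $g$ is a multiple of $f$. The normalisation gives $g=f$.

**Step 3: the case $m=0$.** Apply Proposition 7 to $F_1,\dots,F_k$ together with the function $\ell_0$. Let $O'$ be an open neighbourhood of $(Y(f),Z(f),I(f))$, and let
$$\mathcal B_N=\mathcal G_N\cap\{(Y_N,Z_N,\langle W\rangle_N)\notin O'\}.$$
We claim that there is $\varepsilon>0$ such that, for all large $N$,
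$$C_N>\langle W\rangle_N+2\varepsilon\quad\text{on }\mathcal B_N.\tag{13}$$

Otherwise there are $N_j\to\infty$ and outcomes in $\mathcal B_{N_j}$ for which $C_{N_j}\le\langle W\rangle_{N_j}+1/j$. By (11) we may assume that $\langle W\rangle_{N_j}$ converges. Proposition 7(b) then gives a limit pair $(g,m')$ with
$$I(g)+S(m')^{1/p}\le\lim_j\langle W\rangle_{N_j}=\int Wg^2 .$$
By Step 2, and (12) when $u=0$, we get $g=f$ and then $m'=0$. So $(Y_{N_j},Z_{N_j},\langle W\rangle_{N_j})$ enters $O'$ along a subsequence. This contradiction proves (13).

Split $\mathcal B_N$ according to the integer $i$ with $\langle W\rangle_N\in[i\varepsilon,(i+1)\varepsilon)$. By (11), $i$ ranges over a fixed finite set. By (11), (13) and Proposition 7(a),
$$\widetilde{\mathbb P}_N[\mathcal B_N]\le\sum_ie^{((i+1)\varepsilon+o(1))N^{d-2}}\,\mathbb P[C_N>(i+2)\varepsilon]\longrightarrow0 .$$
Thus $\widetilde{\mathbb P}_N[\mathcal G_N\setminus\mathcal B_N]\ge1/4$ for large $N$. Take $O'=O\times(I(f)-\delta,I(f)+\delta)$. Then (11) gives
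$$\mathbb P[(Y_N,Z_N)\in O]\ge\tfrac14e^{-(I(f)+\delta+o(1))N^{d-2}}.$$
Letting $\delta\to0$ proves the proposition for $m=0$ and every choice of $Y_N$.

**Step 4: inserting a condensate.** Let $m>0$ and $\varepsilon>0$. Choose $h\ge0$, whose support is a cube $\Lambda\ni0$, such that $\sum_y h_y^2=1$ and $\mathcal E(h)\le(S+\varepsilon)\|h\|_q^2$. Put
$$t=m^{1/p}\,\|h\|_q^{-2}\,N^{d-2}.$$
Then $\sum_y(th_y^2)^p=mN^d$ and $t\,\mathcal E(h)\le(S+\varepsilon)m^{1/p}N^{d-2}$.

Let $\ell(t)$ be the occupation field of $X$ up to time $t$. Let $\Gamma_t$ be the event that
$$X_{[0,t]}\subset\Lambda,\qquad X_t=0,\qquad\|\ell(t)/t-h^2\|_\infty\le\beta_t .$$
If $\beta_t\to0$ slowly enough, the ergodic theorem shows that the probability of $\Gamma_t$ for the chain in (D) tends to $h_0^2>0$. Since $\sum_yV_yh_y^2=\mathcal E(h)$, it follows that
$$P_0[\Gamma_t]\ge e^{-t(\mathcal E(h)+o(1))}.\tag{14}$$

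Let $K\ni0$ be a finite set containing the coordinates on which $F_1,\dots,F_k$ depend, and let $K'=\Lambda-K+K$. The function $F_\bullet=1\{\ell_0>0,\ |\ell|_{K'}\le1\}$ satisfies $\theta_{F_\bullet}(v)>0$ for $v>0$, by (E1). Let $D'$ be a closed ball in the interior of $D$. Since $f>0$ on $D'$, we have $\langle1_{D'},F_\bullet\rangle_f>0$.

Apply Step 3 with the extra coordinate $\langle1_{D'},F_\bullet\rangle_N$, and use a union bound over the sites of $D'_N$. This gives a deterministic site $x=x_N\in D'_N$ such that the set of fields
$$A=\big\{\ell:\ |(Y_N,Z_N)(\ell)-(Y(f),Z(f))|<\varepsilon,\ F_\bullet(\tau_x\ell)=1\big\}$$
satisfies $\mathbb P[L\in A]\ge e^{-(I(f)+o(1))N^{d-2}}$.

Take $\ell\in A$, and add to it the field $\ell(t)$ of a path in $\Gamma_t$, translated to start at $x$. Only boundedly many terms of $Y_N$ and $Z_N$ change. They involve only coordinates in $x+K'$, where $\ell\le1$. By subcriticality, $Y_N$ changes by $N^{-d}\,o(t^p)=o(1)$. By the choice of $t$, $Z_N$ increases by $m+o(1)$. Both errors are uniform.

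Now use (E2) at $x$, noting that $A\subset\{\ell_x>0\}$. Condition further on the walk $X$ in (E2) realising the translate of $\Gamma_t$. Then $X_t=x$. By the Markov property, $L-\ell(t)$ again has the law of $L$ given $L_x>0$. Therefore, for large $N$,
$$\mathbb P\big[|(Y_N,Z_N)-(Y(f),Z(f)+m)|<2\varepsilon\big]\ge P_0[\Gamma_t]\;\mathbb P[L\in A].$$
Use (14) and let $\varepsilon\to0$. ∎

## 5. Proof of Theorem 1

Proposition 8 is the lower bound.

For the upper bound, let $A\subset\mathbb R^{k+1}$ be closed and let $a<\inf_AJ$. By Proposition 7(b), for large $N$ no configuration satisfies both $(Y_N,Z_N)\in A$ and $C_N\le a$. Proposition 7(a) then gives the upper bound.

It remains to show that $J$ is good and that the infimum is attained. Let $\mathcal K_a$ be the set of limits of sequences $(Y_{N_j},Z_{N_j})(\omega_j)$ with $N_j\to\infty$ and $\limsup_j C_{N_j}(\omega_j)\le a$. It is closed by a diagonal argument. By Proposition 7(b),
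$$\mathcal K_a\subset\{(Y(f),Z(f)+m):\ I(f)+Sm^{1/p}\le a\}\subset\{J\le a\}.$$
The middle set is bounded, by Lemma 6.

Conversely, let $J(w)\le a$ and $\varepsilon>0$. By Propositions 8 and 7(a), for large $N$,
$$\mathbb P[|(Y_N,Z_N)-w|<\varepsilon]>\mathbb P[C_N>a+\varepsilon].$$
Hence $w\in\mathcal K_a$. The three sets therefore coincide and are compact, which proves both claims. The statement about $Y_N$ follows by contraction. ∎

For the process-level statement, view the empirical field as the point $(\langle\chi,F\rangle_N)_{\chi,F}$ of a product space, and apply the Dawson–Gärtner theorem [DZ, Theorem 4.6.1]. The rate function is the supremum of the finite-dimensional ones. By Lemma 6, each map $f\mapsto\langle\chi,F\rangle_f$ is continuous on the compact set $\{I\le a\}$. So this supremum is at most $a$ exactly when all coordinates are given by a single $f$ with $I(f)\le a$. The coordinates with $F=\ell_0$ determine $f$.

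## 6. Proofs of Theorems 2–5

Since $N^d/|D_N|\to1/|D|$ and the rate function is good, Theorem 1 also applies to the averages $M_N(F)$.

### Proof of Theorem 2

Replacing $F$ by $-F$, it suffices to treat the first case. Write $\Theta=\Theta_F$.

Choose $b\ge0$ with $\theta_F(b^2)>\nu$. A profile equal to $b$ on $D$ has $\Theta>\nu$. For any profile $f$ with $\Theta(f)>\nu$, continuity gives $s\in(0,1)$ with $\Theta(\sqrt u+s(f-\sqrt u))=\nu$. Hence
$$\Theta(f)>\nu\quad\Longrightarrow\quad J_F(\nu)\le s^2I(f)<I(f).\tag{15}$$
In particular $J_F(\nu)$ is finite. It is attained by Theorem 1, and it is positive because $\nu\ne\theta_F(u)$. Theorem 1 and (15) give the upper bound.

For the lower bound, let $f\in\mathcal M$. We need profiles $f_\varepsilon$ with $\Theta(f_\varepsilon)>\nu$ and $I(f_\varepsilon)\to I(f)$.

The set $\{z\in D:\theta_F(f(z)^2)\le\nu\}$ has positive measure. So it contains an $L^q$-Lebesgue point $z_0$ of $f$ in the interior of $D$. Put $c=f(z_0)$. Since $\theta_F(c^2)<\theta_F(b^2)$, smoothing $(b-c)$ times the indicator of a ball gives $\eta\in C_c^\infty$ with
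$$\alpha:=\int\big(\theta_F((c+\eta)^2)-\theta_F(c^2)\big)>0 .$$
Let $f_\varepsilon=|f+\eta((\cdot-z_0)/\varepsilon)|$. The perturbation has energy $\varepsilon^{d-2}I(\eta)$, so $I(f_\varepsilon)\to I(f)$. Since $f(z_0+\varepsilon\,\cdot)\to c$ in $L^q_{\rm loc}$, Lemma 6 gives
$$\varepsilon^{-d}\,|D|\,\big(\Theta(f_\varepsilon)-\nu\big)\to\alpha>0 .$$
This proves the lower bound.

Finally, apply the upper bound of Theorem 1 to the event $\{M_N(F)\ge\nu,\ \operatorname{dist}(Y_N,Y(\mathcal M))\ge\delta\}$. The infimum of the rate over the corresponding closed set, if finite, is attained at some $f\notin\mathcal M$ with $\Theta(f)\ge\nu$. By (15) and the definition of $\mathcal M$, $I(f)>J_F(\nu)$. Dividing by $\mathbb P[\mathcal A_N]$ gives the last claim. ∎

### Proof of Theorem 3

The sharp Sobolev inequality [LL, Theorem 8.3] states that $I(\varphi)\ge S_c\|\varphi\|_q^2$ on $\dot H^1$, where
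$$S_c=\frac{\pi(d-2)}2\Big(\frac{\Gamma(d/2)}{\Gamma(d)}\Big)^{2/d}.$$
We first show that $S<S_c$. Since $(\log\Gamma)'(t)\le\log t$, Jensen's inequality gives $\log(\Gamma(d)/\Gamma(d/2))\le\frac d2\log\frac{3d}4$. Hence
$$S_c\ge\frac{2\pi(d-2)}{3d},$$
which exceeds $1$ for $d\ge4$ and exceeds $2/3$ for $d=3$.

Testing with $h=G(0,\cdot)$ gives $S\le1/G(0,0)$. We have $G(0,0)>1$ in all dimensions, and $G(0,0)=1.516\ldots$ for $d=3$. So $S<S_c$.

Put $z=\nu|D|$. By Lemma 6, $Z(f)^{1/q}\le(I(f)/S_c)^{1/2}+C(u,D)$. Therefore $J_{F_*}(\nu)\ge(S_c-o(1))z^{1/p}$ as $\nu\to\infty$. On the other hand, Theorem 1 with $f\equiv\sqrt u$ and $m\downarrow z$ shows that the lower limit in Theorem 3 is at least $-Sz^{1/p}$. ∎

### Proof of Theorem 4

All connections below are through vacant sites. Let $J_\infty$ be the infimum in the statement. It is finite, since a profile may vanish on $D$.

Let $F_R$ be the indicator that $0$ is not connected to a site at sup-distance $R$. This is a non-decreasing local function, and $\theta_{F_R}\uparrow\vartheta$ as $R\to\infty$.

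*Upper bound.* The event in the theorem implies $M_N(F_R)\le\nu$ for every $R$. Let $f_R$ minimise $I$ subject to $\Theta_{F_R}\le\nu$, so that $I(f_R)\le J_\infty$. By Theorem 1, the upper limit is at most $-\sup_RI(f_R)$.

Let $f$ be an $L^2_{\rm loc}$ limit point of $(f_R)$ as $R\to\infty$. By Lemma 6 and monotonicity in $R$, $\Theta_{F_R}(f)\le\nu$ for all $R$. Hence $\int_D\vartheta(f^2)\le\nu|D|$, and $J_\infty\le I(f)\le\sup_RI(f_R)$. This proves the upper bound and shows that $f$ is a minimiser.

*Making the constraint strict.* As $\vartheta$ is non-decreasing, we may replace $f$ by $f\wedge\sqrt u$. If the constraint is an equality, choose a density point $z_0$ of $\{z\in D:\vartheta(f(z)^2)>0\}$. Multiply $f$ by $1-\eta((\cdot-z_0)/s)$, where $\eta\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ near $0$. Since $\vartheta(0)=0$, this makes the constraint strict. Since $f$ is bounded and $d\ge3$, it changes the energy by $o(1)$ as $s\to0$.

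It therefore suffices to prove the lower bound $-I(f)$ when $\int_D\vartheta(f^2)=(\nu-5\varepsilon)|D|$ for some $\varepsilon>0$.

*Lower bound.* Choose $r$ with $\mathbb P[B(0,r)\cap\mathcal C^u_\infty=\emptyset]\le\varepsilon$. For $R>r$, let $H_R$ be the indicator that some $y\in B(0,r)$ is connected inside $B(0,R)$ to a site of sup-norm $R$, but is not connected inside $B(0,R)$ to $0$. Then
$$1\{x\notin\mathcal C_\infty^u\}\le1\{B(x,r)\cap\mathcal C^u_\infty=\emptyset\}+H_R(\tau_xL).\tag{16}$$

As $R\to\infty$, $H_R$ decreases to the indicator that $B(0,r)$ meets an infinite cluster not containing $0$. At every level there is almost surely at most one infinite cluster [T1, Theorem 1.1]. So $\lim_R\theta_{H_R}\le\vartheta$ pointwise.

The continuous functions $(\theta_{H_R}-\theta_{F_R})_+$ thus decrease to $0$. They are bounded by $|B(0,r)|\,e^{-v/G(0,0)}$. By Dini's theorem, we can fix $R$ such that $\theta_{H_R-F_R}\le\varepsilon$ on all of $[0,\infty)$. Theorem 1, applied to the non-monotone function $H_R-F_R$, gives
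$$N^{2-d}\log\mathbb P[M_N(H_R-F_R)\ge2\varepsilon]\to-\infty.\tag{17}$$

The event $\mathcal B_N=\{M_N(F_R)<\nu-4\varepsilon\}$ has probability at least $e^{-(I(f)+o(1))N^{d-2}}$, by Theorem 1. It is decreasing in $\mathcal I^u$. By the Harris–FKG inequality for interlacements [T2, Theorem 3.1],
$$\mathbb P[B(x,r)\cap\mathcal C^u_\infty=\emptyset\mid\mathcal B_N]\le\varepsilon\quad\text{for all }x.$$
So, given $\mathcal B_N$, the average over $D_N$ of the first term on the right of (16) is at most $2\varepsilon$ with probability at least $1/2$. Consequently
$$\mathbb P\big[|D_N\setminus\mathcal C^u_\infty|\le\nu|D_N|\big]\ge\tfrac12\,\mathbb P[\mathcal B_N]-\mathbb P[M_N(H_R-F_R)\ge2\varepsilon].$$
Together with (17), this completes the proof. ∎

### Proof of Theorem 5

Apply Proposition 7 with $u=0$ to the functions $F$ and $\ell_0$. Along any sequence of configurations with $C_N\le a+1$, each limit point of $\mathrm{Err}_{N,k}$ has the form
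$$k^{-d}\sum_Q\Big|k^d\int_Q\theta_F(f^2)-\theta_F\Big(k^d\int_Qf^2\Big)\Big|,\qquad I(f)\le a+1 .$$
Since $\theta_F$ is Lipschitz, the $L^1$ Poincaré inequality bounds this expression by
$$\frac{C(F)}k\int_{[0,1]^d}|f\,\nabla f|\le\frac{C(F,a)}k .$$
This is less than $\delta/2$ for $k\ge k_0$. Hence, for large $N$, $\mathrm{Err}_{N,k}\ge\delta/2$ implies $C_N>a+1$. Since Proposition 7(a) is uniform in the starting point, for large $N$,
$$\sup_xP_0[\mathrm{Err}_{N,k}(\tau_xL^X)\ge\delta/2]\le e^{-(a+1/2)N^{d-2}}.$$

Fix $x$, and condition on the walk up to its $N^d$-th jump. The expected number of later visits to $B(x,2N)$ is $O(N^2)$, and so is the expected time later spent there. With conditional probability at least $1/2$, both are at most $N^{5/2}$. In that case $\mathrm{Err}_{N,k}(\tau_xL^X)$ and $\mathrm{Err}_{N,k}(\tau_xL^{(N)})$ differ by $O(N^{5/2-d})$. Thus, for large $N$,
$$\sup_xP_0[\mathrm{Err}_{N,k}(\tau_xL^{(N)})>\delta]\le2e^{-(a+1/2)N^{d-2}}.$$

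Finally, $L^{(N)}$ vanishes outside $B(0,N^d)$ and $\theta_F(0)=F(0)$. So the error is zero outside a deterministic set of $O(N^{d^2})$ sites $x$. A union bound over this set and division by $P_0[\mathcal A_N]$ finish the proof. ∎
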